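\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\CA{{\mathcal A}}
\def\CE{{\mathcal E}}
\def\CG{{\mathcal G}}
\def\CH{{\mathcal H}}
\def\CK{{\mathcal K}}
\def\CN{{\mathcal N}}
\def\CO{{\mathcal O}}
\def\CS{{\mathcal S}}
\def\CZ{{\mathcal Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\pa{\partial}
\def\ba{{\mathbf a}}
\def\bk{{\boldsymbol\kappa}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{{\rm Re\,}}
\renewcommand{\Im}{{\rm Im\,}}

\title{On the rate of magnetic reconnection at X-points for linearized\\ resistive magnetohydrodynamics in a bounded domain}
\author{Claude}
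\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the planar compressible MHD equations, linearized at a current-free magnetic field with finitely many X-points, as the resistivity $\eta$ tends to $0$. For a cold plasma in a disc centered at a linear X-point, Craig and McClymont, and Hassam, found that reconnection takes a time of order $|\ln\eta|^2$. We prove this law in every smooth bounded domain and for any number of X-points, and we compute the limiting profile of the reconnected flux. The geometry enters only through a finite Green matrix. We also show that all the energy outside the ideal eigenmodes is dissipated on the time scale $|\ln\eta|$.\\
We then locate the gas pressure $\beta$ at which this mechanism fails. Up to a power of $|\ln\eta|$, the threshold is $\beta=\eta$. Below it the cold law persists, and above it the flux stays frozen for a time which is a power of $\beta/\eta$.
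\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^2$ be a bounded connected open set with smooth boundary, and let $\psi\in\mathcal C^\infty(\bar\Omega;\R)$ be harmonic. We suppose that its critical points $X_1,\dots,X_N$, $N\geq1$, are non-degenerate and lie in $\Omega$. They are called \emph{nulls} or \emph{X-points}, and the eigenvalues of ${\rm Hess}\,\psi(X_j)$ are written $\pm\kappa_j$, with $\kappa_j>0$. For small $\eta>0$ and $\beta\in[0,1]$, we are interested in the system
\begin{equation}\label{sys}
\left\{\begin{array}{l}
\pa_ta=-v\cdot\nabla\psi+\eta\Delta a\,,\\
\pa_tv=-(\Delta a)\nabla\psi-\sqrt\beta\,\nabla\sigma\,,\\
\pa_t\sigma=-\sqrt\beta\,\dv v\,,
\end{array}\right.
\qquad a=\sqrt\beta\,v\cdot\vec n=0\ \text{ on }\pa\Omega\,.
\end{equation}
It defines a contraction semigroup $e^{t\CA_{\eta,\beta}}$ on the space $\CH$ of triples $U=(a,v,\sigma)\in H_0^1\times L^2\times L^2$, with the energy norm $\|U\|^2=\|\nabla a\|^2+\|v\|^2+\|\sigma\|^2$. In the cold case $\beta=0$ we drop $\sigma$ and write $\CA_\eta$. We set
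\[
L=|\ln\eta|\,,\qquad \ba(t)=\big(a(t,X_1),\dots,a(t,X_N)\big)\in\C^N .
\]

System (\ref{sys}) is the linearization of resistive magnetohydrodynamics at the field $\nabla^\perp\psi$, with resistivity $\eta$ and sound speed $\sqrt\beta$ (see Section \ref{sAppl}). The number $a(t,X_j)$ is the magnetic flux which has still to be reconnected at $X_j$. It is constant if $\eta=0$, and diffusion alone would remove it in a time $1/\eta$. Reconnection is called \emph{fast} when it takes only a power of $L$.

Craig and McClymont \cite{CM1} and Hassam \cite{Has} discovered that it is fast when $\beta=0$, $\psi=x_1x_2$ and $\Omega$ is the unit disc. The variables then separate, and the fundamental radial mode has period close to $2L$ and decay time close to $2L^2/\pi^2$. The cause is the focusing of waves onto the null \cite{BS}. The initial value problem and the non-radial modes were studied in the same geometry in \cite{CW,CM2}, and this has become a basic model of time-dependent reconnection \cite[\S7.1]{PF}.

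Two questions have accompanied this model. The first is whether the law survives without the circular symmetry, which leaves the waves nowhere to go except into the null; see the discussion in \cite{MHD}. There are simulations in a square \cite{TPM} and with two nulls \cite{MH}. The second is how much gas pressure is needed to stop the process, which has been addressed by scaling arguments and numerically \cite{CM2,MC,PF}. We know of no proof on either question. The recent rigorous constructions of reconnecting solutions, such as \cite{CDP,CH}, concern the occurrence of a change of topology in nonlinear systems, rather than its rate as $\eta\to0$.

We answer both questions for (\ref{sys}). The main obstacle to the first is that a general domain can trap rays, so that waves may reach a null after a very long delay. We make no assumption on trapping.\\

We need some notation. Let $G(x,y)=-\ln|x-y|+H(x,y)$ be the Dirichlet Green function of $\Omega$, normalized by $-\Delta_xG=2\pi\delta_y$. Define a real symmetric matrix $\CG$ by
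\[
\CG_{jk}=G(X_j,X_k)\quad(j\neq k)\,,\qquad \CG_{jj}=H(X_j,X_j)+\ln\kappa_j\,.
\]
Let $\Sigma=\bigcup_j\pi\kappa_j(2\mathbb Z+1)$. For $\nu\in\Sigma$, let $\Pi_\nu$ be the projection of $\C^N$ onto the coordinates $j$ such that $\nu\in\pi\kappa_j(2\mathbb Z+1)$. On its range we consider the matrices
\[
\CG_\nu=\Pi_\nu\CG\Pi_\nu\,,\qquad S_\nu={\rm diag}\Big(\kappa_j\sin\frac{\nu}{2\kappa_j}\Big)\,,
\]
where the sines equal $\pm1$. We also put
\begin{equation}\label{deflambda}
\lambda_\nu=\frac{i\nu}{L}+\frac{i\nu}{L^2}\ln\frac{|\nu|}{L}-\frac{\pi|\nu|}{2L^2}\,.
\end{equation}
An initial datum $U_0=(a_0,v_0,0)$ is called \emph{admissible} if $a_0\in H^2\cap H_0^1$, if $\Delta a_0$ and $v_0$ are Lipschitz and vanish on $\pa\Omega$, and if $\|\Delta a_0\|_{W^{1,\infty}}+\|v_0\|_{W^{1,\infty}}\leq1$.

\begin{theorem}\label{thmFlux}
Let $\beta=0$ and $\tau_0>0$. As $\eta\to0$,
\begin{equation}\label{law}
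\ba(t)=\sum_{\nu\in\Sigma}\frac2\nu\,e^{\lambda_\nu t}\,S_\nu\exp\Big(-\frac{2i\nu t}{L^2}\,\CG_\nu\Big)\Pi_\nu\ba(0)+o(1)\,,
\end{equation}
uniformly for $t\geq\tau_0L^2$ and for admissible data.
\end{theorem}

For one null, with $\nu_k=(2k+1)\pi\kappa_1$, this reads
\[
a(t,X_1)=\frac{4a_0(X_1)}{\pi}\sum_{k\geq0}\frac{(-1)^k}{2k+1}\,e^{-\pi\nu_kt/2L^2}\cos\Big[\frac{\nu_kt}{L}+\frac{\nu_kt}{L^2}\Big(\ln\frac{\nu_k}{L}-2\CG_{11}\Big)\Big]+o(1)\,.
\]
The decay time is thus $2L^2/(\pi^2\kappa_1)$ in every domain. With several nulls there is a further effect. If $\kappa_j/\kappa_k$ is a ratio of odd integers, the two nulls exchange flux at leading order, because $\CG_{jk}>0$. The exponents in (\ref{law}) come from eigenvalues. Let
\[
\CS=\{\lambda\in\C\setminus\{0\}:|\arg\lambda|\leq3\pi/4\}\,,\qquad \CZ_\nu=\{-2i\nu g: g\text{ eigenvalue of }\CG_\nu\}\subset i\R\,.
\]

\begin{theorem}\label{thmSpec}
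Let $R>\pi\min_j\kappa_j$, $R\notin\Sigma$. The spectrum of $\CA_\eta$ in $\CS\cap\{|\lambda|\leq R/L\}$ consists of eigenvalues, and its Hausdorff distance to
\[
\{\lambda_\nu+\zeta L^{-2}:\ \nu\in\Sigma,\ |\nu|<R,\ \zeta\in\CZ_\nu\}
\]
is $o(L^{-2})$ as $\eta\to0$.
\end{theorem}

The energy is released sooner than the flux. Let $\CA_0$ be the skew-adjoint generator of the cold ideal system $\eta=\beta=0$, and let $\Pi$ be the orthogonal projection onto the closed span of its eigenvectors. These include the flows along field lines, which do not interact with $a$.

\begin{theorem}\label{thmEnergy}
Let $\beta=0$ and $U_0\in\CH$. If $t_\eta/L\to+\infty$ and $\ln t_\eta=o(L)$, then
\[
\lim_{\eta\to0}\big\|e^{t_\eta\CA_\eta}U_0-e^{t_\eta\CA_0}\Pi U_0\big\|=0\,.
\]
In particular, the energy dissipated before time $t_\eta$ tends to $\|(I-\Pi)U_0\|^2$.
\end{theorem}

We now restore the pressure, and write $\ba^\beta$ to show the dependence on $\beta$.

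\begin{theorem}\label{thmPressure}
There are an absolute constant $\theta>0$ and a constant $C=C(\Omega,\psi)$ such that, for small $\eta$ and admissible data:
\begin{enumerate}[(i)]
\item If $0\leq\beta\leq1$ and $0\leq t\leq1/\eta$, then
\[
|\ba^\beta(t)-\ba^0(t)|\leq C\sqrt{\beta/\eta}\;L^{3/2}(1+t)^{3/2}+C\sqrt\eta\,.
\]
\item If $\eta\leq\beta\leq1$ and $0\leq t\leq(\beta/\eta)^\theta$, then
\[
|\ba^\beta(t)-\ba^\beta(0)|\leq C(\eta/\beta)^\theta\,.
\]
\end{enumerate}
\end{theorem}

By (ii), linear reconnection is never fast at a fixed positive pressure. The two parts together place the threshold at $\beta=\eta$, up to logarithms.

\begin{corollary}\label{cor}
Fix an admissible datum and $0<\tau_0<\tau_1$, and let $\beta$ depend on $\eta$. Then
\[
\lim_{\eta\to0}\int_{\tau_0}^{\tau_1}\sum_{j}\frac{|a(\tau L^2,X_j)|^2}{\kappa_j^2}\,d\tau=\sum_j\frac{|a_0(X_j)|^2}{\kappa_j^2}\int_{\tau_0}^{\tau_1}\Phi(\kappa_j\tau)\,d\tau\,,
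\]
where
\begin{enumerate}[(i)]
\item $\Phi(s)=\frac8{\pi^2}\sum_{k\geq0}(2k+1)^{-2}e^{-(2k+1)\pi^2s}$ if $0\leq\beta\leq\eta L^{-10}$\,;
\item $\Phi\equiv1$ if $\eta L^{3/\theta}\leq\beta\leq1$\,.
\end{enumerate}
\end{corollary}

Several of our tools are known. Comparison with a model operator at each critical point of a Morse function, followed by a passage from resolvent to semigroup bounds, is the method used for $-h^2\Delta+iV$ in \cite{Hen}. Green matrices like $\CG$ occur for planar domains with small holes \cite{WHK}. The determinants of Section \ref{sFlux} are of the kind used to count resonances \cite{DZ}, and Section \ref{sEnergy} contains a frequency-localized form of the Gearhart--Pr\"uss argument \cite{EN}. Two steps are particular to our problem. To deal with trapping, we bound the number of oscillations of the Fourier transform of $\ba$, as one would for a rational function of known degree. To prove Theorem \ref{thmPressure} (ii), we use the fact that $\pa_1\pa_2$ commutes with the incompressible dynamics at an X-point.

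Our results are linear. They say nothing about amplitudes at which the null collapses nonlinearly \cite{MC,TPM}, nor about guide fields or nulls in dimension three. We have not tried to optimize $\theta$ or the powers of $L$ in Corollary \ref{cor}. Also, Theorem \ref{thmSpec} is not a spectral gap statement, since $\CA_\eta$ has a continuum on the negative real axis \cite{MTBF}.\\

Section \ref{sModels} treats two model problems, and Section \ref{sScalar} reduces the cold system to a scalar equation. Theorems \ref{thmSpec}, \ref{thmFlux} and \ref{thmEnergy} are proved in Sections \ref{sSpec}, \ref{sFlux} and \ref{sEnergy}. The two parts of Theorem \ref{thmPressure} occupy Sections \ref{sSmall} and \ref{sLarge}. Section \ref{sAppl} recalls the physical model and proves Corollary \ref{cor}.

Throughout, $\eta$ is small. Constants may depend on $\Omega$, $\psi$ and on parameters declared fixed, but not on $\eta$, $\beta$, $t$ or the admissible datum. Norms of functions without a subscript are $L^2$ norms, and $\log$ is the principal logarithm.

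\section{Model problems}\label{sModels}
Near a null, a cold plasma is described at low frequency by a radial equation, while a plasma with $\beta\gg\eta$ is almost incompressible.

\subsection{The radial model}
For $\lambda\in\CS$ we set
\[
Z=Z(\lambda)=\lambda(L-\log\lambda)\,.
\]
We shall often use that $|s+\eta\lambda|\geq(s+\eta|\lambda|)/3$ for $s\geq0$ and $\lambda\in\CS$.

\begin{lemma}\label{lemRadial}
Fix $\kappa,r_0,R>0$. Let $\lambda\in\CS$ with $|\lambda|\leq1$ and $|\Re\lambda|\leq R/L$. Let $y\in\mathcal C^1([0,r_0])$ and $h\in\mathcal C^0([0,r_0])$ satisfy
\[
ry'(r)=\lambda^2\int_0^r\frac{h(\rho)\,\rho\,d\rho}{\kappa^2\rho^2+\eta\lambda}\,,\qquad |h|\leq\CN\,,\qquad|h-y|\leq\Gamma r^{1/2}\,.
\]
Put $\CE=|\lambda|^2\CN+|\lambda|\Gamma$ and $q=r_0y'(r_0)$. Then $|y|\leq C(|y(0)|+\CE)$, and
\begin{equation}\label{radial}
q=\frac\lambda\kappa\sinh\Big(\frac Z{2\kappa}\Big)y(0)+\CO(\CE)\,,\qquad
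y(r_0)-q\ln(\kappa r_0)=\cosh\Big(\frac Z{2\kappa}\Big)y(0)+\CO(\CE)\,.
\end{equation}
Moreover $\Re Z$ is bounded.
\end{lemma}

\begin{proof}
Let $\mu=\lambda/\kappa$ and
\[
\varpi(r)=\frac{\kappa^2r^2}{\kappa^2r^2+\eta\lambda}\,,\qquad
\ell(r)=\int_0^r\varpi\,\frac{d\rho}\rho=\frac12\big(\log(\kappa^2r^2+\eta\lambda)-\log(\eta\lambda)\big)\,.
\]
We have $|\Im\ell|\leq\pi/2$ and $|\Re\ell|\leq C(L+|\ln|\lambda||)$, so $\Re(\mu\ell)$ is bounded. The function $z=ry'/\mu=\mu\int_0^r\varpi h\,d\rho/\rho$ satisfies
\begin{equation}\label{char}
r\pa_r\big[e^{\mp\mu\ell}(y\pm z)\big]=\mu e^{\mp\mu\ell}\big[(1-\varpi)z\pm\varpi(h-y)\big]\,.
\end{equation}
With $s=r^2/(\eta|\lambda|)$ we have $|z|\leq C|\lambda|\CN\ln(1+s)$, $|1-\varpi|\leq C/(1+s)$ and $|\varpi|\leq C$. Hence the right-hand side of (\ref{char}) is $\CO(\CE)$ in $L^1((0,r_0);dr/r)$. It follows that, uniformly on $[0,r_0]$,
\[
y=y(0)\cosh(\mu\ell)+\CO(\CE)\,,\qquad z=y(0)\sinh(\mu\ell)+\CO(\CE)\,.
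\]
Finally, $q=\mu z(r_0)$ and $\mu\ell(r_0)=Z/(2\kappa)+\mu\ln(\kappa r_0)+\CO(|\lambda|^2)$. Since $|y(0)|=|h(0)|\leq\CN$, Taylor's formula gives (\ref{radial}).
\end{proof}

\subsection{The incompressible model in the plane}
Let $\psi_0(y)=\kappa y_1y_2$ and $\nabla^\perp=(-\pa_2,\pa_1)$. The adjoint of the incompressible system at this null is
\begin{equation}\label{incomp}
\pa_sA=\Delta A+\nabla\psi_0\cdot\nabla^\perp\varphi\,,\qquad \nabla^\perp\pa_s\varphi=(\Delta A)\nabla\psi_0-\nabla p\,,\qquad y\in\R^2\,.
\end{equation}
Although the field lines separate exponentially, suitable solutions spread only polynomially. We write $|f|_k=\sum_{|\gamma|\leq k}\sup\langle y\rangle^k|\pa^\gamma f|$.

\begin{lemma}\label{lemIncomp}
For every $k$ there are $k'=k'(k)$ and $C=C(k,\kappa)$ with the following property. Let $0<\eps\leq1$, and let the Fourier transforms $\hat A_0,\hat\varphi_0$ be smooth with compact support in $\{|\xi_1\xi_2|\geq\eps\}$. Then (\ref{incomp}) has a solution with data $(A_0,\varphi_0)$, smooth in $s\geq0$ with values in the Schwartz space, such that
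\[
|A|_k+|\varphi|_k+|\pa_s\varphi|_k+|p|_k\leq C\Big(\frac{1+s}{\eps}\Big)^{k'}\big(|A_0|_{k'}+|\varphi_0|_{k'}\big)\,.
\]
\end{lemma}

\begin{proof}
For Schwartz functions, the second equation is equivalent to
\[
\Delta\pa_s\varphi=\kappa(y_1\pa_1-y_2\pa_2)\Delta A\,,\qquad\Delta p=\nabla\psi_0\cdot\nabla\Delta A\,.
\]
Let $b=|\xi|\hat A$, $u=|\xi|\hat\varphi$, $D_i=\xi_i\pa_{\xi_i}$, $Y=\kappa(D_1-D_2)$ and $m=\kappa(\xi_1^2-\xi_2^2)/|\xi|^2$. The system becomes
\begin{equation}\label{fourier}
\pa_sb=-|\xi|^2b-(Y-m)u\,,\qquad\pa_su=-(Y+m)b\,.
\end{equation}
Up to terms of order zero, $b\pm u$ are transported by $\pm Y$, and $Y(\xi_1\xi_2)=0$. The method of characteristics gives a global smooth solution, whose support remains a compact subset of $\{|\xi_1\xi_2|\geq\eps\}$.

Let $V=(b,u)$ be smooth with such a support, and solve (\ref{fourier}) with a source term $F$. Since $Y$ is divergence-free, for every integer $l\geq0$,
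\begin{align*}
\frac12\frac d{ds}\||\xi|^lV\|^2&=-\||\xi|^{l+1}b\|^2+2l\int m|\xi|^{2l}\Re(b\bar u)+\Re\langle|\xi|^{2l}F,V\rangle\\
&\leq l^2\kappa^2\||\xi|^{l-1}V\|^2+\||\xi|^lF\|\,\||\xi|^lV\|\,.
\end{align*}
By induction on $l$, the norms $\||\xi|^lV\|$ grow polynomially if those of $F$ do.

The fields $D_i$ commute with $Y$, and $|D^\gamma m|\leq C_\gamma$, $|D^\gamma|\xi|^2|\leq C_\gamma|\xi|^2$. Thus, when $V$ solves (\ref{fourier}), $D^\gamma V$ solves it with a source bounded by $C\langle\xi\rangle^2\sum_{|\gamma'|<|\gamma|}|D^{\gamma'}V|$. By induction on $|\gamma|$,
\[
\|\langle\xi\rangle^lD^\gamma V(s)\|\leq C(1+s)^{k''}\big(|A_0|_{k''}+|\varphi_0|_{k''}\big)\,,\qquad k''=k''(l,\gamma)\,.
\]
On the support, $|\xi_i|^{-1}\leq|\xi|/\eps$ and $|\xi|^{-1}\leq\eps^{-1/2}$. We may therefore replace $D^\gamma$ by $\pa_\xi^\gamma$, and divide by powers of $|\xi|$, at the cost of powers of $\langle\xi\rangle/\eps$. This bounds every Schwartz seminorm of $\hat A$, $\hat\varphi$, $\pa_s\hat\varphi$ and $\hat p$ as stated.
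\end{proof}

\section{Reduction to a scalar equation}\label{sScalar}
We write $c=|\nabla\psi|$ and $d(x)=\min_j|x-X_j|$, so that $c$ and $d$ are comparable. We fix $r_0$ such that the discs $B(X_j,2r_0)$ are disjoint and contained in $\Omega$, and we put $B_j=B(X_j,r_0)$. In $B_j$ we write $r=|x-X_j|$. The inverse of the Dirichlet Laplacian $-\Delta$ is denoted by $\CK$.

\subsection{The semigroup}
Let $\mathcal B(v,\sigma)=-\sqrt\beta(\nabla\sigma,\dv v)$. For $\beta>0$ this operator is skew-adjoint on $\{\sigma\in H^1,\ \dv v\in L^2,\ v\cdot\vec n=0\}$; for $\beta=0$ it is the zero operator. Let $\mathcal Cf=(f\nabla\psi,0)$. Then
\[
\CA_{\eta,\beta}(a,V)=(\eta\Delta a-\mathcal C^*V,\ \mathcal BV-\mathcal C\Delta a)\,,
\]
with domain given by $a\in H^2\cap H_0^1$, $V\in\mathcal D(\mathcal B)$ and $\eta\Delta a-\mathcal C^*V\in H_0^1$. We have
\[
\Re\langle\CA_{\eta,\beta}U,U\rangle=-\eta\|\Delta a\|^2\,.
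\]
The equation $(1-\CA_{\eta,\beta})U=(F,F')$ is equivalent to
\[
\big(\eta+\CK+\mathcal C^*(1-\mathcal B)^{-1}\mathcal C\big)\Delta a=\mathcal C^*(1-\mathcal B)^{-1}F'-F\,,\qquad V=(1-\mathcal B)^{-1}(F'-\mathcal C\Delta a)\,,
\]
and the operator on the left is bounded and coercive on $L^2$. By the Lumer--Phillips theorem, $\CA_{\eta,\beta}$ generates a contraction semigroup.

An admissible datum lies in the domain, and $\|U_0\|+\|\CA_{\eta,\beta}U_0\|\leq C$. The energy inequality for $U$ and $\pa_tU$ gives
\begin{equation}\label{apriori}
\sup_{t\geq0}\big(\|U\|+\|\pa_tU\|+\sqrt\eta\|\Delta a\|\big)\leq C\,,\qquad\eta\int_0^\infty\big(\|\Delta a\|^2+\|\Delta\pa_ta\|^2\big)dt\leq C\,.
\end{equation}
In particular, $\ba\in H^1(0,+\infty)$ for each $\eta$.

\subsection{The resolvent for a cold plasma}
Let $\beta=0$ and $\lambda\in\CS$. On $H^2\cap H_0^1$ we consider
\[
P(\lambda)=-\Delta+\lambda^2W\,,\qquad W=\frac1{c^2+\eta\lambda}\,,\qquad|W|\leq\frac C{d^2+\eta|\lambda|}\,.
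\]
The equation $(\lambda-\CA_\eta)(\hat a,\hat v)=(a_0,v_0)$ is equivalent to
\[
P(\lambda)\hat a=W(\lambda a_0-v_0\cdot\nabla\psi)\,,\qquad\lambda\hat v=v_0-(\Delta\hat a)\nabla\psi\,.
\]
As $P(\lambda)$ is Fredholm of index $0$, the point $\lambda$ is in the resolvent set if $P(\lambda)$ is injective, and is an eigenvalue otherwise. For real $\omega\neq0$,
\begin{equation}\label{imag}
\Im\langle P(i\omega)u,u\rangle=\eta\omega^3\|Wu\|^2\,,
\end{equation}
so $i\R\setminus\{0\}$ lies in the resolvent set. The function $E=\lambda\hat a-a_0$ satisfies
\begin{equation}\label{eqE}
P(\lambda)E=f_\lambda:=\Delta a_0-\lambda Wv_0\cdot\nabla\psi\,,\qquad\Delta\hat a=W(\lambda E+v_0\cdot\nabla\psi)\,.
\end{equation}
For admissible data, we denote by $\hat\ba(\lambda)$ and $\mathbf E(\lambda)$ the vectors of values of $\hat a$ and $E$ at the nulls. They continue the Laplace transforms of $\ba$ and $\ba'$, and
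\begin{equation}\label{hata}
\hat\ba(\lambda)=\big(\ba(0)+\mathbf E(\lambda)\big)/\lambda\,.
\end{equation}

Let $\|f\|_*=\sup d^{3/2}|f|$. From the standard bound $|\nabla_xG(x,y)|\leq C/|x-y|$ we get
\begin{equation}\label{green}
|\CK f|+d^{1/2}|\nabla\CK f|\leq C\|f\|_*\,.
\end{equation}
Since $c|W|\leq C/d$, admissible data satisfy
\begin{equation}\label{source}
\|f_\lambda\|_*\leq C(1+|\lambda|)\,,\qquad\CK f_\lambda(X_j)=-a_0(X_j)+\CO(|\lambda|)\,.
\end{equation}

\subsection{A weighted embedding}
\begin{lemma}\label{lemWeyl}
Let $w=(d^2+\eta^2)^{-1}$. The singular values of the embedding $\iota:H_0^1(\Omega)\to L^2(\Omega;w\,dx)$ satisfy
\[
s_k(\iota)^2\leq C\Big(\frac{L^2}{k^2}+\frac Lk\Big)\,,\qquad k\geq1\,.
\]
In particular $\|w^{1/2}u\|\leq CL\|\nabla u\|$ on $H_0^1$.
\end{lemma}

\begin{proof}
The last assertion follows from the logarithmic Hardy inequality $\|u/(d\ln(C_0/d))\|\leq C\|\nabla u\|$, where $C_0=3\,{\rm diam}\,\Omega$.

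Let $n(\Lambda)$ be the number of $k$ with $s_k(\iota)\geq1/\Lambda$. We apply Neumann bracketing to the discs $B(X_j,\eta)$, the annuli $\{\eta<r<r_0\}$ and the rest of $\Omega$. The discs, by scaling, and the rest contribute at most $C(1+\Lambda^2)$. In the variables $(\ln r,\arg(x-X_j))$, an annulus is a flat cylinder of length at most $CL$, on which $w\,dx$ is bounded by the area element. It contributes at most $C(1+L\Lambda)(1+\Lambda)$. As $n(\Lambda)=0$ for $\Lambda<1/(CL)$, we obtain $n(\Lambda)\leq C(L\Lambda+L\Lambda^2)$ for all $\Lambda>0$. Take $\Lambda=1/s_k(\iota)$.
\end{proof}

\subsection{Local coordinates near a null}\label{ssCoord}
Identify $\R^2$ with $\C$. Near $X_j$ we have $\psi=\Re F$ with $F$ holomorphic, $c=|F'|$ and $\kappa_j=|F''(X_j)|$. The function $F''(X_j)/F'$ has a simple pole at $X_j$ with residue $1$. A primitive $s+i\vartheta$ of it therefore maps a punctured neighborhood of $X_j$ conformally onto a half-cylinder $(-\infty,s_0)\times\R/2\pi\mathbb Z$. In these coordinates,
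\begin{equation}\label{cyl}
c^2\Delta=\kappa_j^2(\pa_s^2+\pa_\vartheta^2)\,,\qquad dx=\kappa_j^{-2}c^2\,ds\,d\vartheta\,,\qquad e^s/C\leq c\leq Ce^s\,.
\end{equation}

\section{Small eigenvalues for a cold plasma}\label{sSpec}
In this section we prove Theorem \ref{thmSpec}. We glue the radial models together by means of the Green function. Let $\bk={\rm diag}(\kappa_j)$ and
\[
M(\lambda)=\cosh\big(\tfrac12Z\bk^{-1}\big)+\lambda\,\CG\,\bk^{-1}\sinh\big(\tfrac12Z\bk^{-1}\big)\,.
\]

\begin{proposition}\label{propGlue}
Fix $R>0$. There is $\delta>0$ such that the following holds for $\lambda\in\CS$ with $|\lambda|\leq\delta$ and $|\Re\lambda|\leq R/L$. If $u\in H^2\cap H_0^1$, $f=P(\lambda)u$ and $\alpha=(u(X_j))_j$, then $\|u\|_\infty\leq C(|\alpha|+\|f\|_*)$ and
\begin{equation}\label{reduced}
M(\lambda)\alpha=\big(\CK f(X_j)\big)_j+\CO\big(|\lambda|^2|\alpha|+|\lambda|\,\|f\|_*\big)\,.
\end{equation}
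\end{proposition}

\begin{proof}
Let $u_j(r)$ be the mean of $u$ on the circle $|x-X_j|=r$. Put
\[
\CN=\|u\|_\infty+\max_j\sup_{B_j}r^{-1/2}|u-u_j|\,,\qquad\Gamma=\|f\|_*+|\lambda|^2\CN\,.
\]
The number $\CN$ is finite because $H^2\subset\mathcal C^{1/2}$. Let $W_j=\mathbf 1_{B_j}(\kappa_j^2r^2+\eta\lambda)^{-1}$. In $B_j$ we have $c^2=\kappa_j^2r^2+\CO(r^3)$, hence $|W-W_j|\leq C/r$, and also $|W_j|\leq C/r^2$. Thus $\|Wu-\sum_jW_ju_j\|_*\leq C\CN$. With $h_j=\lambda^2W_ju_j$, we deduce from (\ref{green}) that
\[
u=g-\sum_j\CK h_j\,,\qquad|g|+d^{1/2}|\nabla g|\leq C\Gamma\,.
\]
Let
\[
q_j=\frac1{2\pi}\int h_j\,,\qquad n_j(x)=\frac1{2\pi}\int\ln|x-y|\,h_j(y)\,dy\,.
\]
The function $n_j$ is $\mathcal C^1$ and radial about $X_j$, it satisfies $\Delta n_j=h_j$, and it equals $q_j\ln|x-X_j|$ outside $B_j$. By the mean value property, $\CK h_j=q_jH(\cdot,X_j)-n_j$. Hence $u=g-\sum_kq_kG(\cdot,X_k)$ outside the discs, while in $B_j$
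\[
u=g+n_j-\phi_j\,,\qquad\phi_j=q_jH(\cdot,X_j)+\sum_{k\neq j}q_kG(\cdot,X_k)\,.
\]
Here $\phi_j$ is harmonic in $B_j$, and $\phi_j(X_j)=(\CG q)_j-q_j\ln\kappa_j$.

Consider the radial function $y_j=g(X_j)+n_j-\phi_j(X_j)$. It satisfies $y_j(0)=\alpha_j$, $r_0y_j'(r_0)=q_j$, and
\[
|u_j-y_j|\leq C\Gamma r^{1/2}\,,\qquad|u-y_j|\leq C(\Gamma+|q|)r^{1/2}\quad\text{in }B_j\,.
\]
Lemma \ref{lemRadial} applies to $y=y_j$, $h=u_j$, with $\CE\leq C(|\lambda|^2\CN+|\lambda|\|f\|_*)$. It gives $|y_j|+|q_j|\leq C(|\alpha|+\CE)$, and so
\[
\CN\leq C\big(|\alpha|+\|f\|_*+|\lambda|^2\CN\big)\,.
\]
For small $\delta$ the last term is absorbed. This proves the first assertion, and shows that $\CE$ is bounded by the remainder in (\ref{reduced}). Finally, the definition of $y_j$ gives
\[
y_j(r_0)-q_j\ln(\kappa_jr_0)+(\CG q)_j=g(X_j)=\CK f(X_j)+\CO(|\lambda|^2\CN)\,,
\]
and (\ref{reduced}) follows from (\ref{radial}).
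\end{proof}

\begin{lemma}\label{lemLow}
Fix $R,\eps>0$ and $\nu\in\Sigma$, and let $\lambda\in\CS$ depend on $\eta$. In each of the following cases, $\lambda$ is in the resolvent set for small $\eta$, and the estimate is uniform for admissible data.
\begin{enumerate}[(i)]
\item If $|L\lambda|\leq R$ and $\dist(L\lambda,i\Sigma)\geq\eps$, then $|\hat\ba(\lambda)|\leq CL$.
\item If $\lambda=\lambda_\nu+\zeta L^{-2}$ with $\zeta=o(L)$ and $\dist(\zeta,\CZ_\nu)\geq\eps$, then
\begin{equation}\label{pole}
L^{-2}\hat\ba(\lambda)=\frac2\nu\,S_\nu(\zeta+2i\nu\CG_\nu)^{-1}\Pi_\nu\ba(0)+o(1)\,.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases we shall see that $\|M^{-1}\|\leq CL$. Since $|\lambda|\leq C/L$, the term $|\lambda|^2|\alpha|$ in (\ref{reduced}) can then be absorbed. For $f=0$ we get $\alpha=0$ and $u=0$, so $P(\lambda)$ is injective.

In case (i), $M=\cosh(\frac12L\lambda\bk^{-1})+o(1)$ has a bounded inverse. Moreover $\|M-I\|\leq C(|Z|^2+|\lambda|)\leq CL|\lambda|$. By (\ref{reduced}) and (\ref{source}), $\mathbf E$ is bounded and
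\[
M\big(\ba(0)+\mathbf E\big)=(M-I)\ba(0)+\CO(|\lambda|)=\CO(L|\lambda|)\,.
\]
We conclude with (\ref{hata}).

In case (ii), we write $\lambda_\nu=\frac{i\nu}L(1+\frac1L\log\frac{i\nu}L)$ and find $Z(\lambda_\nu)=i\nu+\CO(L^{-2}\ln^2L)$. Between $\lambda_\nu$ and $\lambda$ we have $Z'=L(1+o(1))$. Therefore
\[
Z(\lambda)=i\nu+L^{-1}\big(\zeta+o(1+|\zeta|)\big)\,.
\]
Decompose $M$ into blocks along ${\rm Ran}\,\Pi_\nu\oplus\ker\Pi_\nu$. The second diagonal block tends to an invertible matrix, and the off-diagonal blocks are $\CO(1/L)$. The first diagonal block is
\[
\frac i{2L}\Big[(\zeta+2i\nu\CG_\nu)S_\nu^{-1}+o(1+|\zeta|)\Big]\,.
\]
Since $\|(\zeta+2i\nu\CG_\nu)^{-1}\|\leq C/(1+|\zeta|)$, the Schur complement formula gives
\[
L^{-1}M^{-1}=-2iS_\nu(\zeta+2i\nu\CG_\nu)^{-1}\Pi_\nu+o(1)\,.
\]
Now (\ref{reduced}) and (\ref{source}) give $\mathbf E=-M^{-1}\ba(0)+\CO(1)$, and (\ref{pole}) follows from (\ref{hata}).
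\end{proof}

\begin{proof}[Proof of Theorem \ref{thmSpec}]
Take a sequence $\eta\to0$ and eigenvalues $\lambda\in\CS$ with $|L\lambda|\leq R$. By (i), after extraction, $L\lambda\to i\nu$ with $\nu\in\Sigma$ and $|\nu|<R$. By (ii), $\dist(L^2(\lambda-\lambda_\nu),\CZ_\nu)\to0$.

Conversely, let $\zeta_0=-2i\nu g\in\CZ_\nu$. Choose an admissible datum for which $\ba(0)\neq0$ is an eigenvector of $\CG_\nu$ with eigenvalue $g$. The integral of (\ref{pole}) over any small circle around $\zeta_0$ has a non-zero limit. Hence, for small $\eta$, the corresponding disc in the $\lambda$-plane contains an eigenvalue.
\end{proof}

\section{Reconnected flux for a cold plasma}\label{sFlux}
We now prove Theorem \ref{thmFlux}. Since $\ba\in H^1(0,+\infty)$, Fourier inversion gives, for $t>0$,
\begin{equation}\label{inversion}
\ba(t)=\frac1{2\pi}\int_\R e^{i\omega t}\,\hat\ba(i\omega)\,d\omega\,,
\end{equation}
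as an improper integral. The main task is to discard the frequencies $|\omega|\gg1/L$.

\subsection{Bounds on the imaginary axis}
\begin{lemma}\label{lemAxis}
There is $\delta>0$ such that, for admissible data,
\[
|\mathbf E(i\omega)|\leq\frac C\omega\quad(0<\omega\leq\delta)\,,\qquad\int_\Lambda^{2\Lambda}|\mathbf E(i\omega)|^2d\omega\leq\frac C\Lambda\quad(\Lambda\geq\delta/2)\,.
\]
\end{lemma}

\begin{proof}
Let $\lambda=i\omega$ with $0<\omega\leq1$, so that $\Re Z=\pi\omega/2$. For $\alpha\in\C^N$ put $q=\lambda\bk^{-1}\sinh(\frac12Z\bk^{-1})\alpha$. Then $|q|\leq C\omega|\alpha|$ and, since $\CG$ is real symmetric,
\[
|\Im\langle M\alpha,q\rangle|=\sum_j\frac\omega{2\kappa_j}\sinh\Big(\frac{\pi\omega}{2\kappa_j}\Big)|\alpha_j|^2\geq\frac{\omega^2|\alpha|^2}C\,.
\]
Thus $\omega|\alpha|\leq C|M\alpha|$. The first bound follows from (\ref{reduced}) if $\delta$ is small.

Let now $\omega\geq\delta/2$ and $\rho=\sqrt{\eta/\omega}$. By (\ref{eqE}),
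\[
E=\lambda^{-2}(c^2+\eta\lambda)(\Delta E+\Delta a_0)-\lambda^{-1}v_0\cdot\nabla\psi\,.
\]
Hence $|E|\leq C\rho^2(|\Delta E|+1)+C\rho/\omega$ in $B(X_j,\rho)$. The interior elliptic estimate in this disc gives
\[
|E(X_j)|\leq C\rho^{-1}\|E\|_{L^2(B(X_j,\rho))}+C\rho\|\Delta E\|\leq C\rho\|\Delta E\|+C/\omega\,.
\]
It remains to note that $\eta\int\|\Delta E(i\omega)\|^2d\omega\leq C$, by (\ref{apriori}) and Plancherel's theorem.
\end{proof}

\subsection{Counting oscillations}
Lemma \ref{lemAxis} gives no decay in time by itself. We show that, at frequencies of size $\Lambda$, the function $\mathbf E$ behaves like a rational function of degree $L\Lambda(1+\Lambda)$.

\begin{lemma}\label{lemDet}
Let $\Lambda\geq1/L$ and $n=L\Lambda(1+\Lambda)$. In the region $\{\Lambda/2<|\lambda|<4\Lambda,\ |\arg\lambda|<3\pi/4\}$ there is a holomorphic function $D$, with no zero on $i\R$, such that $D\mathbf E$ is holomorphic and
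\[
|D|+\Lambda|D\mathbf E|\leq e^{Cn}\,,\qquad|D(\Lambda)|\geq e^{-Cn}\,.
\]
\end{lemma}

\begin{proof}
In this region $|W|\leq Cw$, because $\Lambda\geq\eta$. On $H_0^1$, equation (\ref{eqE}) reads
\[
(I+K)E=\CK f_\lambda\,,\qquad K=K(\lambda)=\iota^*(\lambda^2W/w)\,\iota\,.
\]
By Lemma \ref{lemWeyl},
\[
s_k(K)\leq C\Lambda^2s_{\lceil k/2\rceil}(\iota)^2\leq C(n^2/k^2+n/k)\,.
\]
Let $\pi_m$ be the orthogonal projection onto the first $m$ eigenvectors of $\iota^*\iota$, and $K_1=(I-\pi_m)K(I-\pi_m)$. As $\|K_1\|\leq C\Lambda^2s_{m+1}(\iota)^2$, we can choose $m\leq Cn$ so that $\|K_1\|\leq1/2$ in the whole region. The operator $K_0=K-K_1$ has rank at most $2m$, and $s_k(K_0)\leq s_k(K)+1/2$. By Stirling's formula,
\begin{equation}\label{prod}
\prod_k\big(1+2s_k(K_0)\big)\leq\prod_{k\leq2m}C(1+n/k)^2\leq e^{Cn}\,.
\end{equation}
Put $Q=(I+K_1)^{-1}K_0$ and $D=\det(I+Q)$. Then $I+K=(I+K_1)(I+Q)$, so $D$ vanishes only at eigenvalues of $\CA_\eta$. For an operator $Q$ of finite rank, both $|\det(I+Q)|$ and $|\det(I+Q)|\,\|(I+Q)^{-1}\|$ are at most $\prod_k(1+s_k(Q))$; see \cite[Ch.~V, \S5]{GK}. With (\ref{green}), (\ref{source}) and (\ref{prod}), this gives
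\[
|D|+|D|\,\|\nabla E\|\leq e^{Cn}\,.
\]
Next, $E=\CK(f_\lambda-\lambda^2WE)$ and $\|w^{1/2}G(\cdot,X_j)\|\leq CL^{3/2}$. By Lemma \ref{lemWeyl},
\[
\Lambda|\mathbf E|\leq C\Lambda(1+\Lambda)+C\Lambda^3L^{5/2}\|\nabla E\|\leq Cn^3(1+\|\nabla E\|)\,.
\]
This proves the upper bound, and shows that the singularities of $D\mathbf E$ are removable.

At $\lambda=\Lambda$ the operator $K$ is non-negative, so $\|(I+K)^{-1}\|\leq1$. Since $1/D=\det(I-(I+K)^{-1}K_0)$, the lower bound also follows from (\ref{prod}).
\end{proof}

\begin{lemma}\label{lemOsc}
Fix a connected open set $\mathcal U\subset\C$ containing $[1,2]$, and $z_0\in\mathcal U$. Let $n\geq1$, and let $F_1,F_2$ be holomorphic in $\mathcal U$, with $|F_1|,|F_2|\leq e^n$, $|F_2(z_0)|\geq e^{-n}$ and $F_2\neq0$ on $[1,2]$. Then $F=F_1/F_2$ satisfies, for all $T>0$ and $S\geq1$,
\[
\Big|\int_1^2e^{iTx}F(x)\,dx\Big|\leq\frac{CnS}T+\int_1^2|F|\,\mathbf 1_{\{|F|>S\}}\,dx\,.
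\]
\end{lemma}

\begin{proof}
By the two-constants theorem, there is $x_0\in[1,2]$ with $|F_2(x_0)|\geq e^{-Cn}$. Write $F_i^*(z)=\overline{F_i(\bar z)}$. For $s\in[-S,S]$, the function
\[
\Theta_s=F_1F_2^*+F_1^*F_2-2sF_2F_2^*
\]
is holomorphic and bounded by $4Se^{2n}$ in a fixed neighborhood of $[1,2]$. On $[1,2]$ it equals $2|F_2|^2(\Re F-s)$. In particular $|\Theta_s(x_0)|\geq e^{-Cn}|s-\Re F(x_0)|$. By Jensen's inequality, the equation $\Re F=s$ has at most
\[
C\Big(n+\ln_+\frac S{|s-\Re F(x_0)|}\Big)
\]
solutions in $[1,2]$. The integral of the number of solutions over $s\in[-S,S]$ is the total variation of $\Re F$ truncated at the levels $\pm S$. This variation is therefore at most $CnS$, and the same holds for $\Im F$. We integrate the truncated functions by parts. The truncation changes $F$ by at most $|F|\mathbf 1_{\{|F|>S\}}$.
\end{proof}

\begin{proposition}\label{propTail}
There is $C$ such that, for all $R\geq1$, $t>0$ and admissible data,
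\[
\Big|\int_{|\omega|\geq R/L}e^{i\omega t}\,\hat\ba(i\omega)\,d\omega\Big|\leq C\Big(\frac{L^2}{Rt}+\sqrt{\frac Lt}\Big)\,.
\]
\end{proposition}

\begin{proof}
By complex conjugation it is enough to treat $\omega>0$. The term $\ba(0)/\lambda$ of (\ref{hata}) contributes $\CO(L/(Rt))$. For $\Lambda=2^lR/L$, $l\geq0$, let
\[
I_\Lambda=\int_\Lambda^{2\Lambda}e^{i\omega t}\,\mathbf E_j(i\omega)\frac{d\omega}\omega=\frac1\Lambda\int_1^2e^{i\Lambda tx}F(x)\,dx\,,\qquad F(x)=\frac{\Lambda\,\mathbf E_j(i\Lambda x)}x\,.
\]
By Lemma \ref{lemDet}, we may apply Lemma \ref{lemOsc} with $F_2(x)=D(i\Lambda x)$, $z_0=-i$, $T=\Lambda t$ and $n=CL\Lambda(1+\Lambda)$.

If $\Lambda\leq\delta/2$, then $|F|\leq C$ by Lemma \ref{lemAxis}. Taking $S=C$, we get $|I_\Lambda|\leq CL/(\Lambda t)$.

If $\Lambda>\delta/2$, then $\|F\|_{L^2(1,2)}\leq C$ by Lemma \ref{lemAxis}, so $\Lambda|I_\Lambda|\leq C(nS/T+1/S)$. We take $S=\sqrt{T/n}$ when $T\geq n$, and otherwise use $\Lambda|I_\Lambda|\leq C$. In both cases
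\[
|I_\Lambda|\leq\frac C\Lambda\sqrt{\frac nT}\leq C\sqrt{\frac L{\Lambda t}}\,.
\]
Summing the two geometric series gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{thmFlux}}
Fix $R\geq1$, $R\notin\Sigma$. For $\nu\in\Sigma\cap(0,R)$, choose a fixed rectangular contour $\gamma_\nu$ around $\CZ_\nu$, contained in $\{|\Re\zeta|\leq\pi\nu/4\}$. For small $\eta$, the contours $\lambda_\nu+L^{-2}\gamma_\nu$ are disjoint and lie in the triangle with vertices $0$, $iR/L$ and $(-1+iR)/L$. By Lemma \ref{lemLow}, they enclose all the eigenvalues in this triangle.

We apply Cauchy's theorem to $e^{\lambda t}\hat\ba(\lambda)$ in the triangle. By Lemma \ref{lemLow} (i), $|\hat\ba|\leq C_RL$ near the vertex $0$ and on the two sides which are not on $i\R$. These sides therefore contribute at most $C_RL/t$. On each rectangle $|e^{\lambda t}|\leq1$, so (\ref{pole}) gives, uniformly in $t\geq0$,
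\[
\frac1{2\pi i}\oint_{\lambda_\nu+L^{-2}\gamma_\nu}e^{\lambda t}\,\hat\ba(\lambda)\,d\lambda=\frac2\nu\,e^{\lambda_\nu t}S_\nu\exp\Big(-\frac{2i\nu t}{L^2}\CG_\nu\Big)\Pi_\nu\ba(0)+o(1)\,.
\]
The lower half-plane is treated in the same way. By (\ref{inversion}) and Proposition \ref{propTail}, for $t\geq\tau_0L^2$ the remainder in (\ref{law}) is at most
\[
o(1)+\frac C{R\tau_0}+C\sum_{\nu\in\Sigma,\ |\nu|>R}e^{-\pi|\nu|\tau_0/2}\,,
\]
where $C$ does not depend on $R$. We let $\eta\to0$ and then $R\to+\infty$.\qed

\section{Semigroup estimates}\label{sEnergy}
This section contains the proof of Theorem \ref{thmEnergy}.

\subsection{The ideal operator}
Let $\Omega'=\Omega\setminus\{X_1,\dots,X_N\}$. We define $\CA_0(a,v)=(-v\cdot\nabla\psi,-(\Delta a)\nabla\psi)$ on the pairs in $\CH$ such that $v\cdot\nabla\psi\in H_0^1$ and $c\Delta a\in L^2(\Omega')$. Cutting off near the nulls shows that $\mathcal C_0^\infty(\Omega')$ is dense in $\{u\in H_0^1:u/c\in L^2\}$. Hence $a\mapsto-(\Delta a)\nabla\psi$ is the adjoint of the closed operator $v\mapsto v\cdot\nabla\psi$ from $L^2$ to $H_0^1$, and $\CA_0$ is skew-adjoint. Its kernel is $\{(0,v):v\cdot\nabla\psi=0\}$. Its eigenvectors with eigenvalue $i\omega\neq0$ are given by
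\begin{equation}\label{idealEig}
a\in H_0^1\,,\quad a/c\in L^2\,,\quad-c^2\Delta a=\omega^2a\ \text{ in }\Omega'\,,\qquad v=-i\omega c^{-2}a\nabla\psi\,.
\end{equation}

For $F\in\CH$, the vector $U_\eta=(1-\CA_\eta)^{-1}F$ satisfies $\|U_\eta\|^2+\eta\|\Delta a_\eta\|^2=\Re\langle F,U_\eta\rangle$. Passing to the limit in distributions, we see that it converges weakly to $U=(1-\CA_0)^{-1}F$. Since $\Re\langle F,U\rangle=\|U\|^2$, the convergence is strong. By the Trotter--Kato theorem \cite{EN}, $e^{t\CA_\eta}\to e^{t\CA_0}$ strongly for each fixed $t\geq0$.

\subsection{A resolvent estimate}
\begin{proposition}\label{propRes}
Let $\omega_0\in\R\setminus\bigcup_j\kappa_j\mathbb Z$, and suppose that $i\omega_0$ is not an eigenvalue of $\CA_0$. There are an open interval $J\ni\omega_0$ and $C>0$ such that $\|(i\omega-\CA_\eta)^{-1}\|\leq CL$ for $\omega\in J$ and small $\eta$.
\end{proposition}

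\begin{proof}
Let $\tilde w=(c^2+\eta)^{-1}$, which is comparable to $|W|$ for $\lambda=i\omega$ with $\omega$ near $\omega_0$. Put $\|u\|_{\tilde w}=\|\tilde w^{1/2}u\|$. We first prove that
\begin{equation}\label{claim}
P(i\omega)u=\tilde wg\quad\Longrightarrow\quad\|u\|_{\tilde w}\leq CL\|g\|_{\tilde w}\,.
\end{equation}
If not, there are sequences $\eta\to0$, $\omega\to\omega_0$ and solutions with $\|u\|_{\tilde w}^2=L$ and $\|g\|_{\tilde w}=o(L^{-1/2})$. The real and imaginary parts of $\langle P(i\omega)u,u\rangle$ give, in view of (\ref{imag}),
\begin{equation}\label{dissip}
\|\nabla u\|^2\leq CL\,,\qquad\int\eta\tilde w^2|u|^2dx=o(1)\,.
\end{equation}

We use the coordinates (\ref{cyl}) near $X_j$. Where $s\leq-L/2+2$, the function $\eta\tilde w$ is bounded below, so this region contributes $o(1)$ to $\|u\|^2_{\tilde w}$. On the cylinder $-L/2\leq s\leq s_0$, the measures $\tilde w\,dx$ and $ds\,d\vartheta$ are comparable, and $\eta\tilde w$ is comparable to $e^{-2s-L}$. There, with $k=\omega/\kappa_j$,
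\[
(\pa_s^2+\pa_\vartheta^2+k^2)u=h\,,\qquad|h|\leq C(|g|+\eta\tilde w|u|)\,.
\]
By (\ref{dissip}) and the Cauchy--Schwarz inequality, $h=o(1)$ both in $L^2$ and in $L_s^1L_\vartheta^2$.

Expand $u=\sum u_m(s)e^{im\vartheta}$. Then $u_m''+(k^2-m^2)u_m=h_m$, and $|k^2-m^2|$ is bounded below. If $|m|<|k|$, both $u_m$ and $u_m''$ are $o(1)$ in $L^2(-L/2,-L/2+2)$. So the Cauchy data of $u_m$ at $-L/2$ are $o(1)$, and by Duhamel's formula $u_m=o(1)$ uniformly on the cylinder. These modes contribute $o(L)$ to $\|u\|^2_{\tilde w}$.

Let $u^\sharp$ be the sum of the other modes. Take $\chi\in\mathcal C_0^\infty(-L/2,s_0)$ with bounded derivative, equal to $1$ on $[-L/2+1,s_0-1]$. Testing the equation against $\chi^2u^\sharp$ gives, in $L^2(ds\,d\vartheta)$,
\[
\|\chi u^\sharp\|^2\leq C\|h\|^2+C\|\chi'u\|^2\leq o(1)+C\|u\|^2_{L^2(\Omega)}\,.
\]
Altogether $L\leq o(L)+C\|u\|_{L^2(\Omega)}^2$. By Rellich's theorem, a subsequence of $L^{-1/2}u$ converges weakly in $H_0^1$ to some $a\neq0$. By Fatou's lemma $a/c\in L^2$, so $a$ satisfies (\ref{idealEig}) with $\omega=\omega_0$. This contradiction proves (\ref{claim}). The equation then also gives $\|\nabla u\|\leq CL\|g\|_{\tilde w}$.

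Now let $\|(a_0,v_0)\|\leq1$ in (\ref{eqE}). Since $c|W|\leq C\tilde w^{1/2}$, the solution $E_1\in H_0^1$ of $(-\Delta+\tilde w)E_1=f_{i\omega}$ satisfies $\|\nabla E_1\|+\|E_1\|_{\tilde w}\leq C$. Moreover $P(i\omega)(E-E_1)=(\tilde w+\omega^2W)E_1$. Hence $\|\nabla E\|+\|E\|_{\tilde w}\leq CL$, and (\ref{eqE}) gives $\|\nabla\hat a\|+\|\hat v\|\leq CL$.
\end{proof}

\subsection{Proof of Theorem \ref{thmEnergy}}
The intervals $J$ of Proposition \ref{propRes} cover $\R$ up to a countable set. By the spectral theorem, $\CH$ is the closed span of the eigenvectors of $\CA_0$ and of the vectors $\phi(-i\CA_0)V$, with $\phi\in\mathcal C_0^\infty(J)$ and $\Pi V=0$. As all the semigroups are contractions, it suffices to treat these two kinds of data.

\emph{Continuous spectrum.} Let $U_0=\phi(-i\CA_0)V$ with $\|V\|=1$, and $\mathcal R(\omega)=(i\omega-\CA_\eta)^{-1}$. Put $k(s)=\frac1{2\pi}\int\phi(\omega)e^{-i\omega s}d\omega$ and
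\[
Y(t)=\int_0^\infty k(s-t)\,e^{s\CA_\eta}V\,ds=\frac1{2\pi}\int\phi(\omega)e^{i\omega t}\mathcal R(\omega)V\,d\omega\,.
\]
Plancherel's theorem on the line $\Re\lambda=1/L$, the resolvent identity and Proposition \ref{propRes} give
\[
\int_J\big(\|\mathcal R(\omega)V'\|^2+\|\mathcal R(\omega)^*V'\|^2\big)d\omega\leq CL\|V'\|^2\,,\qquad V'\in\CH\,.
\]
Since $\mathcal R'=-i\mathcal R^2$, one integration by parts in $\langle Y(t),V'\rangle$ shows that $\|Y(t)\|\leq CL/t$.

Let $\eps(T)=\int_{-\infty}^{-T}|k|$. For $t\geq T$ we have $\|Y(t)-e^{(t-T)\CA_\eta}Y(T)\|\leq\eps(T)$. We also have $e^{T\CA_0}U_0=\int_\R k(s-T)e^{s\CA_0}V\,ds$, so that, by strong convergence,
\[
\limsup_{\eta\to0}\|Y(T)-e^{T\CA_\eta}U_0\|\leq\eps(T)\,.
\]
Hence $\limsup\|e^{t_\eta\CA_\eta}U_0\|\leq2\eps(T)$, and we let $T\to+\infty$.

\emph{Eigenvectors.} Elements of $\ker\CA_0$ are stationary for every $\eta$. Let $U=(a,v)$ satisfy (\ref{idealEig}). On each half-cylinder, $a$ is a square integrable solution of $(\pa_s^2+\pa_\vartheta^2+\omega^2/\kappa_j^2)a=0$. By separation of variables, $a$ and its derivatives in $(s,\vartheta)$ are $\CO(e^{\gamma s})$ for some $\gamma>0$.

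Let $\tilde U=(\tilde a,\tilde v)=\chi U$, where $\chi=0$ for $s<-L/4$, and $\chi=1$ outside the regions $s<-L/4+1$, with bounded derivatives in $s$. Then $\tilde U\to U$. Since $\Delta a=0$ on $\pa\Omega$, the vector $\tilde U$ is in the domain of $\CA_\eta$, and
\[
(\CA_\eta-i\omega)\tilde U=\big(\eta\Delta\tilde a,\ -(\Delta\tilde a+\omega^2c^{-2}\tilde a)\nabla\psi\big)\,.
\]
By (\ref{cyl}) this has norm $\CO(\eta^{1/2}+\eta^{\gamma/4})$. As $\ln t_\eta=o(L)$, Duhamel's formula gives $\|e^{t_\eta\CA_\eta}U-e^{i\omega t_\eta}U\|\to0$.\qed

\section{Fast reconnection for a small pressure}\label{sSmall}
We prove Theorem \ref{thmPressure} (i) by using the cold solution $U^0=(a,v,0)$ as an approximate solution. Let $J(t)=\int_0^t\Delta a$. Then $v=v_0-J\nabla\psi$, and
\[
\eta\,\pa_tJ+c^2J=F:=\pa_ta+v_0\cdot\nabla\psi\,,\qquad J(t)=\frac1\eta\int_0^te^{-c^2s/\eta}F(t-s)\,ds\,.
\]
By (\ref{apriori}), $F$ is continuous and uniformly bounded in $H_0^1$. Thus $v$ is continuous with values in $H_0^1$, and $U^0(t)$ is in the domain of $\CA_{\eta,\beta}$.

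Since $\psi$ is harmonic, $\dv v=\dv v_0-\nabla\psi\cdot\nabla J$. For $0<s\leq1/\eta$ we have
\[
\frac c\eta\,e^{-c^2s/\eta}\leq\frac1{\sqrt{\eta s}}\,,\qquad\frac{c^2s}{\eta^2}\,e^{-c^2s/\eta}\leq\frac C{\sqrt{\eta s}\,\sqrt{c^2+\eta/s}}\leq\frac{Cw^{1/2}}{\sqrt{\eta s}}\,.
\]
We differentiate under the integral and apply Lemma \ref{lemWeyl} to $F$. For $t\leq1/\eta$ this gives
\[
\|\dv v(t)\|\leq C+CL\sqrt{t/\eta}\,.
\]
Now $(\pa_t-\CA_{\eta,\beta})U^0=(0,0,\sqrt\beta\dv v)$. By Duhamel's formula, the solution $U^\beta$ with the same datum satisfies
\[
\|U^\beta(t)-U^0(t)\|\leq C\sqrt{\beta/\eta}\;L(1+t)^{3/2}\,.
\]
To pass to the values at the nulls, split $G_j=G(\cdot,X_j)$ as $\min(G_j,L)+(G_j-L)_+$. The first term has norm $\CO(\sqrt L)$ in $H_0^1$, and the second has norm $\CO(\eta)$ in $L^2$. Therefore
\[
|u(X_j)|\leq C\sqrt L\,\|\nabla u\|+C\eta\|\Delta u\|\,,\qquad u\in H^2\cap H_0^1\,.
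\]
We apply this to the first component of $U^\beta-U^0$, whose Laplacian has norm $\CO(\eta^{-1/2})$ by (\ref{apriori}).\qed

\section{Frozen flux for a large pressure}\label{sLarge}
We prove Theorem \ref{thmPressure} (ii). Let $\mathfrak m=\sqrt{\eta/\beta}$, so that $\sqrt\eta\leq\mathfrak m\leq1$. Fix a null $X_j$. After a rotation, we set $x=X_j+\sqrt\eta\,y$ and replace $(a,v,\sigma,\psi)$ by $(a,\sqrt\eta\,v,\sqrt\eta\,\sigma,\psi/\eta)$, keeping the same names. In the disc $|y|<r_0/\sqrt\eta$, the system becomes
\begin{equation}\label{scaled}
\pa_ta=-v\cdot\nabla\psi+\Delta a\,,\qquad\pa_tv=-(\Delta a)\nabla\psi-\mathfrak m^{-1}\nabla\sigma\,,\qquad\dv v=-\mathfrak m\,\pa_t\sigma\,.
\end{equation}
The energy norm is unchanged by this scaling. So (\ref{apriori}) gives, in $L^2$ of the disc and for all $t\geq0$,
\begin{equation}\label{bounds}
\|\nabla a\|+\|\Delta a\|+\|v\|\leq C\,,\qquad\|\dv v\|\leq C\mathfrak m\,.
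\end{equation}
With $\psi_0=\kappa_jy_1y_2$, we also have the pointwise bounds
\begin{equation}\label{taylor}
|\nabla\psi|\leq C|y|\,,\qquad|\nabla\psi-\nabla\psi_0|\leq C\sqrt\eta\,|y|^2\,,\qquad|\nabla a_0|+|v_0|\leq C\sqrt\eta\,.
\end{equation}
Let $\chi(y)=\chi_0(\sqrt\eta\,y)$, where $\chi_0\in\mathcal C_0^\infty(B(0,r_0))$ equals $1$ near $0$. The derivatives of $\chi$ are $\CO(\sqrt\eta)$.

The next lemma says that the current and the velocity remain weakly small in the resistive region.

\begin{lemma}\label{lemWeak}
There is an absolute integer $k\geq1$ such that, for all Schwartz functions $g=(g_1,g_2):\R^2\to\C\times\C^2$, all $\eps\in(0,1]$ and $0\leq t\leq1/\eps$,
\[
\Big|\int\chi\,\big(g_1\Delta a(t)+g_2\cdot v(t)\big)\,dy\Big|\leq C|g|_k\big(\eps^{1/2}+\mathfrak m\,\eps^{-k}\big)\,.
\]
\end{lemma}

\begin{proof}
The absolute integer $k$ may increase from line to line. Let $\chi_1\in\mathcal C_0^\infty((-2,2);[0,1])$ equal $1$ on $[-1,1]$, and define $g^\eps$ by
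\[
\hat g^\eps(\xi)=\hat g(\xi)\prod_{i=1,2}\chi_1(\eps\xi_i)\big(1-\chi_1(\xi_i/\eps)\big)\,.
\]
Then $\|g-g^\eps\|\leq C\eps^{1/2}|g|_k$. By (\ref{bounds}) we may replace $g$ by $g^\eps$. Write
\[
g_1^\eps=-A_0\,,\qquad g_2^\eps=\nabla^\perp\varphi_0+\nabla p_0\,.
\]
The Fourier transforms of $A_0,\varphi_0,p_0$ have compact support in $\{|\xi_1\xi_2|\geq\eps^2\}$. Each of their Schwartz seminorms is bounded by $C\eps^{-k}|g|_k$ for some $k$. Let $(A,\varphi,p)$ be given by Lemma \ref{lemIncomp}. Since $t\leq1/\eps$,
\[
\mathcal M:=|p_0|_6+\sup_{0\leq s\leq t}\big(|A|_6+|\varphi|_6+|\pa_s\varphi|_6+|p|_6\big)\leq C\eps^{-k}|g|_k\,.
\]

For $0\leq\tau\leq t$, let
\[
I(\tau)=\int\nabla a(\tau)\cdot\nabla\big(\chi A(t-\tau)\big)+v(\tau)\cdot\nabla^\perp\big(\chi\varphi(t-\tau)\big)\,dy\,.
\]
The term $\nabla\sigma$ in (\ref{scaled}) is orthogonal to $\nabla^\perp(\chi\varphi)$. Hence
\[
I'=\int\Delta a\,\Big[\chi\pa_sA-\Delta(\chi A)-\nabla\psi\cdot\nabla^\perp(\chi\varphi)\Big]+\int v\cdot\Big[\Delta(\chi A)\nabla\psi-\nabla^\perp(\chi\pa_s\varphi)\Big]\,.
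\]
By (\ref{incomp}) and (\ref{taylor}), the first bracket is $\CO(\sqrt\eta\,\mathcal M)$ in $L^2$, and the second is $\nabla(\chi p)+\CO(\sqrt\eta\,\mathcal M)$. We integrate $\nabla(\chi p)$ by parts and use (\ref{bounds}), which gives $|I'|\leq C\mathfrak m\mathcal M$. Moreover $|I(0)|\leq C\sqrt\eta\,\mathcal M$ by (\ref{taylor}). Thus $|I(t)|\leq C\mathfrak m\mathcal M/\eps$. Finally,
\[
\int\chi\,\big(g_1^\eps\Delta a(t)+g_2^\eps\cdot v(t)\big)=I(t)-\int\chi p_0\dv v(t)+\CO(\sqrt\eta\,\mathcal M)=\CO(\mathfrak m\mathcal M/\eps)\,.\qedhere
\]
\end{proof}

Let $\phi_\rho=\rho^{-2}\phi(\cdot/\rho)$, $0<\rho\leq1$, be a standard mollifier supported in $|y|\leq\rho$. By (\ref{bounds}) and interior elliptic regularity, the $\mathcal C^{1/2}$ seminorm of $a(t)$ in the unit disc is bounded. Therefore
\[
\Big|a(t,0)-\int\phi_\rho\,a(t)\Big|\leq C\rho^{1/2}\,,\qquad t\geq0\,.
\]
By (\ref{scaled}), the derivative of $\int\phi_\rho\,a(t)$ is the integral in Lemma \ref{lemWeak}, with $g=(\phi_\rho,-\phi_\rho\nabla\psi)$. As $|g|_k\leq C\rho^{-k-2}$, we obtain for $t\leq1/\eps$
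\[
|a(t,0)-a_0(0)|\leq C\rho^{1/2}+Ct\rho^{-k-2}\big(\eps^{1/2}+\mathfrak m\,\eps^{-k}\big)\,.
\]
Choose $\eps=\mathfrak m^{1/(k+1)}$ and $\rho=\eps^{1/(2k+7)}$. For $t\leq1/\rho$, the right-hand side is at most $C\rho^{1/2}$. This proves Theorem \ref{thmPressure} (ii) with $\theta=1/\big(4(k+1)(2k+7)\big)$.\qed

\section{Application to magnetic reconnection}\label{sAppl}
\subsection{The resistive MHD equations}
A planar magnetic field $\nabla^\perp\Psi$ in an inviscid barotropic plasma, with density $\varrho$, velocity $v$ and pressure $p(\varrho)$, obeys
\[
\pa_t\varrho+\dv(\varrho v)=0\,,\qquad\varrho(\pa_tv+v\cdot\nabla v)+\nabla p(\varrho)=-(\Delta\Psi)\nabla\Psi\,,\qquad\pa_t\Psi+v\cdot\nabla\Psi=\eta\Delta\Psi\,;
\]
see \cite{PF}. The field lines are the level curves of $\Psi$. They are anchored in the wall, which means that $\Psi=\psi$ on $\pa\Omega$. The harmonic function $\psi$ minimizes the magnetic energy under this condition, and $(\varrho,v,\Psi)=(1,0,\psi)$ is stationary for every $\eta$. Linearization gives (\ref{sys}), where $\beta=p'(1)$, $a$ is the variation of $\Psi$, and $\sigma$ is $\sqrt\beta$ times the variation of $\varrho$.

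The separatrices are the critical level curves of $\Psi$. For smooth $a$, the critical value of $\psi+\eps a$ near $X_j$ is $\psi(X_j)+\eps a(X_j)+\CO(\eps^2)$. To first order, $a(t,X_j)$ is thus the flux which must cross the null before the field lines recover the connections of the equilibrium.

\subsection{The pressure threshold}
\begin{proof}[Proof of Corollary \ref{cor}]
In case (ii) we have $(\beta/\eta)^\theta\geq L^3$. By Theorem \ref{thmPressure} (ii), $\ba(t)\to\ba(0)$ uniformly for $t\leq\tau_1L^2$.

In case (i), Theorem \ref{thmPressure} (i) gives $\ba^\beta-\ba^0=\CO(L^{-1/2})$ for $t\leq\tau_1L^2$. So (\ref{law}) holds for $t=\tau L^2$ with $\tau\in[\tau_0,\tau_1]$, and the series converges absolutely and uniformly there. We expand $|\bk^{-1}\ba|^2$. If $\nu\neq\nu'$, then $L^2|\Im(\lambda_\nu-\lambda_{\nu'})|\to+\infty$, so the cross terms disappear in the limit by the Riemann--Lebesgue lemma. The matrices $\bk^{-1}S_\nu$ and $\exp(-2i\nu\tau\CG_\nu)$ are unitary on the range of $\Pi_\nu$. The diagonal terms therefore add up to
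\[
\sum_{\nu\in\Sigma}\frac4{\nu^2}\,e^{-\pi|\nu|\tau}\,|\Pi_\nu\ba(0)|^2=\sum_j\frac{|a_0(X_j)|^2}{\kappa_j^2}\,\Phi(\kappa_j\tau)\,.\qedhere
\]
\end{proof}

\end{document}
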